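\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Oi}{\mathcal O_\infty}
\newcommand{\Ot}{\mathcal O_2}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bB}{\mathbb B}
\newcommand{\bS}{\mathbb S}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\CA}{$C^*$-algebra}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par\medskip\noindent{\it Proof:}\ }
\newcommand{\QED}{\ \rule{1.5mm}{3mm}\par}

\title{Homotopy Classes of Homomorphisms from $\Oi$\\
to Simple $C^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
The homotopy classes of unital homomorphisms from $\Oi$ to a properly
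infinite unital \CA\ $D$ are parametrized by the kernel of
$\cU(D)/\cU_0(D)\to K_1(D)$. We prove that every countable abelian group
is this kernel for some simple separable nuclear $D$ which is
$KK$-equivalent to $\Oi$. In particular, a simple nuclear properly
infinite \CA\ need not be $K_1$-injective, and the number of homotopy
classes of unital embeddings of $\Oi$ in it can be any of
$1,2,\dots,\aleph_0$. Simple counterexamples to $K_1$-injectivity exist in
the $KK$-equivalence class of every unital Kirchberg algebra.
\end{abstract}

\section{Introduction}

In \cite{LP}, Lin and Phillips showed that any two unital homomorphisms
from $\Oi$ to a purely infinite simple \CA\ $D$ are approximately
unitarily equivalent. The work of Kirchberg and of Phillips \cite{Ph}
replaced the sequence of unitaries by a continuous path, and by Theorem~B
of Gabe's memoir \cite{Ga} such a path exists for every unital $D$. What
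remains is to decide whether the path can start at $1$, or equivalently
whether the two homomorphisms are homotopic. The obstruction lies in
\[
G(D)=\ker\bigl(\cU(D)/\cU_0(D)\to K_1(D)\bigr),
\]
and the homotopy classes are in bijection with this group. It is trivial
for purely infinite simple $D$, by \cite{Cu}. In this paper we show that it
can be an arbitrary countable abelian group, even if $D$ is simple,
separable and nuclear, satisfies the Universal Coefficient Theorem, and
has the $K$-theory of $\Oi$.

An algebra with $G(D)$ trivial is called $K_1$-injective. Blanchard, Rohde
and R\o rdam \cite{BRR} asked whether every properly infinite unital \CA\
has this property; see also Problem LXI of \cite{STW}. Ravnanger, R\o rdam
and Toyota \cite{RRT} have recently shown that the answer is no, even for
nuclear algebras. Their examples are not simple, and their argument does
not compute $G(D)$. Toms \cite{To} has constructed a simple \CA\ which is
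not $K_1$-injective, but it is stably finite and so contains no copy of
$\Oi$. Simple nuclear algebras which are infinite but not purely infinite
go back to R\o rdam \cite{Rr}. What is new here is that the failure of
$K_1$-injectivity occurs in simple infinite algebras, and that the group
$G(D)$ can be prescribed exactly.

There are two main technical results. The first concerns the Hilbert module
over the state space of $\Ot$ introduced in \cite{RRT}. It is shown there
that its unit sphere is disconnected. We add trivial summands to the module
and compute the first nonzero homotopy groups of the resulting spheres and
unitary groups. The second says that certain extensions of Kirchberg
algebras by type I algebras are asymptotically homotopy equivalent, without
stabilization, to simple nuclear \CA s. This lets us carry the computation
over to a simple algebra unchanged.

Our results determine all possible numbers of homotopy classes for
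separable targets. We do not determine which nonabelian groups, if any,
occur as $G(D)$ with $D$ properly infinite. Also, although we obtain
counterexamples with arbitrary $K$-theory, we prescribe $G(D)$ only under
the restriction in Theorem 4.2(2).

Section 1 fixes notation and deduces the classification of homomorphisms by
$G(D)$ from known results. Section 2 contains the computation of homotopy
groups, and Section 3 the passage to simple algebras. The main theorem and
its consequences are in Section 4.

\section{Preliminaries}

We first record the known results about properly infinite algebras that we
need. We then attach an element of $G(D)$ to each pair of unital
homomorphisms from $\Oi$ to $D$, and check that it is a complete invariant.
This section is essentially a combination of \cite{BRR} and \cite{Ga}.

\head{1.1 Notation.}
The standard generators of $\Oi$ are $t_1,t_2,\dots$, and those of $\Ot$
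are $s_1,s_2$. A unital \CA\ is properly infinite exactly when it contains
$\Oi$ unitally. A Kirchberg algebra is a separable nuclear purely infinite
simple \CA. Homotopies of homomorphisms are point-norm continuous. We write
$\cU(D)$ for the unitary group of $D$ and $\cU_0(D)$ for its identity
component. If $J$ is not unital, $\cU(J)$ is the group of unitaries in
$1+J$. We abbreviate ``unital completely positive'' to ucp, and call a map
$\alpha$ \emph{$(F,\ep)$-multiplicative} if
$\|\alpha(ab)-\alpha(a)\alpha(b)\|\le\ep$ for $a,b\in F$.

\head{1.2 Known results.} Let $D$ be a unital \CA.

(1) If $v\in D$ is a partial isometry and $1-v^*v$ and $1-vv^*$ are full
and properly infinite, then there is a unitary $u$ with $uv^*v=v$ and
$[u]=0$ in $K_1(D)$ (\cite{BRR}, Lemma 2.4(i)).

(2) Let $u\in\cU(D)$ satisfy $[u]=0$ in $K_1(D)$. If $\|up-pu\|<1$ for a
projection $p$ such that $p$ and $1-p$ are full and properly infinite, then
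$u\in\cU_0(D)$ (\cite{BRR}, Lemma 2.4(ii)).

(3) Let $B$ be a unital Kirchberg algebra, and let $\varphi,\psi:B\to D$ be
unital homomorphisms with the same $KK$-class. Then there is a continuous
path $(v_t)_{t\ge0}$ in $\cU(D)$ with $v_t\varphi(b)v_t^*\to\psi(b)$ for all
$b\in B$ (a special case of \cite{Ga}, Theorem B).

\head{1.3 Definition.}
Let $\varphi,\psi:\Oi\to D$ be unital homomorphisms. By 1.2(1), applied to
$\psi(t_1)\varphi(t_1)^*$, there is a unitary $u$ with trivial $K_1$-class
such that $u\varphi(t_1)=\psi(t_1)$. Let $\delta(\varphi,\psi)\in G(D)$ be
the class of $u$.

\head{1.4 Proposition.}
The element $\delta(\varphi,\psi)$ is well defined, and the following are
equivalent:
\begin{enumerate}
\item[(1)] $\delta(\varphi,\psi)$ is trivial.
\item[(2)] $\varphi$ and $\psi$ are homotopic.
\item[(3)] $\varphi$ and $\psi$ are approximately unitarily equivalent via
unitaries in $\cU_0(D)$.
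\item[(4)] There is a continuous path $(v_t)_{t\ge 0}$ in $\cU(D)$ with
$v_0=1$ and $v_t\varphi(a)v_t^*\to\psi(a)$ for all $a\in\Oi$.
\end{enumerate}
For fixed $\varphi$, the map $\psi\mapsto\delta(\varphi,\psi)$ induces a
bijection from the set of homotopy classes of unital homomorphisms
$\Oi\to D$ onto $G(D)$.

\pf
Put $p=\varphi(t_1t_1^*)$ and $q=\psi(t_1t_1^*)$, and let $u$ be as in 1.3.
If $w$ is a unitary with trivial $K_1$-class and $\|wpw^*-q\|<1$, then
$u^*w\in\cU_0(D)$ by 1.2(2). So $\delta$ is well defined, and each of (2)
and (3) implies (1). Clearly (4) implies (2) and (3).

Assume (1). The two inclusions of $\Oi$ in the full unital free product
$\Oi*\Oi$ have the same $KK$-class (\cite{LP}, Lemma 1.2), so 1.2(3)
applies to them. Moreover $K_1(\Oi*\Oi)=0$ by \cite{Ge}. Mapping the free
product to $D$, we get a path of unitaries $v_t$ with trivial $K_1$-class
such that $v_t\varphi(a)v_t^*\to\psi(a)$. By the first paragraph
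$v_t\in\cU_0(D)$, so the path can be extended to start at $1$.

Finally, $\delta(\varphi,\psi')=\delta(\psi,\psi')\delta(\varphi,\psi)$,
which gives injectivity. For surjectivity, given $u$ define $\psi$ by
$\psi(t_j)=u\varphi(t_j)$. \QED

\section{Nonvanishing sections}

In this section we construct type I algebras $J_k$ which are
$KK$-equivalent to zero and have properly infinite multiplier algebras. We
show that $\cU(J_k)$ is $2k$-connected and that
$\pi_{2k+1}(\cU(J_k))\cong\Z$ for $k\ge1$.

The technical part is a comparison between all nonvanishing sections of a
field of Hilbert spaces and the constant ones. The lower bound, Lemma 2.3,
is a version with parameters of the fixed point argument in Lemma 2.3 of
\cite{RRT}. The upper bound rests on the fact that the zero set of a
constant section is convex.

\head{2.1 Notation.}
Let $X$ be the state space of $\Ot$. As in \cite{RRT}, let $\cE$ be the
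Hilbert $C(X)$-module obtained by completing $C(X,\Ot)$ for the inner
product
\[
\langle f,g\rangle(\omega)=\omega(f(\omega)^*g(\omega)).
\]
Its fibers are the GNS spaces, and left multiplication gives a unital
homomorphism $\Ot\to\cL(\cE)$. For $k\ge0$ put $\cE_k=\cE\oplus C(X)^k$ and
\begin{align*}
N_k&=\{x\in\cE_k:\langle x,x\rangle\text{ is invertible}\},\\
L_k&=\{(v,c)\in\Ot\oplus\C^k: v^*v\text{ is invertible or }c\ne0\}.
\end{align*}
These sets are open, and $L_k$ maps to $N_k$ as the set of constant
nonvanishing sections. For $k\ge1$ the base point is the last standard
basis vector $e_k$ of $\C^k$. Define $g:\R\oplus\C^k\to\Ot\oplus\C^k$ by
\[
g(t,c)=(t\cdot1,c)\quad(t\ge0),\qquad g(t,c)=(|t|s_1,c)\quad(t\le0).
\]
It maps the unit sphere $S^{2k}$ into $L_k$.

\head{2.2 Lemma.}
For $k\ge1$ the space $L_k$ is $(2k-1)$-connected, and
$\pi_{2k}(L_k)\cong\Z$ with generator $[g]$.

\pf
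Polar decomposition deforms $L_0$ onto the set of isometries. The unitaries
are open and closed in this set. The group $\cU(\Ot)$ is connected and all
nonzero projections in $\Ot$ are equivalent \cite{Cu}, so any two proper
isometries differ by left multiplication by an element of $\cU_0(\Ot)$.
Thus $L_0$ has two path components, those of $1$ and $s_1$. Now $L_k$ is the
union of the open sets $L_0\times\C^k$ and $\Ot\times(\C^k\setminus\{0\})$.
It is therefore weakly equivalent to the join $L_0*S^{2k-1}$, the $2k$-fold
suspension of $L_0$, and $g$ corresponds to the inclusion of
$\{1,s_1\}*S^{2k-1}$. Apply the Hurewicz theorem. \QED

\head{2.3 Lemma.}
For $k\ge1$, the class of $g$ has infinite order in $\pi_{2k}(N_k)$.

\pf
Suppose that $h:S^{2k}\to S^{2k}$ has degree $n\neq0$ and that $g\circ h$
extends to a map from the unit ball $\bB\subset\R\oplus\C^k$ to $N_k$.
Approximating with partitions of unity, we find a finite dimensional
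subspace $V\subset\Ot$ containing $1$ and $s_1$, a number $\ep>0$, and a
continuous map $(b,c):\bB\times X\to V\oplus\C^k$, such that
$(b,c)(x,\omega)=g(h(x))$ for $x\in\partial\bB$ and
\begin{equation}\label{margin}
\omega\bigl(b(x,\omega)^*b(x,\omega)\bigr)+|c(x,\omega)|^2>\ep
\qquad(x\in\bB,\ \omega\in X).
\end{equation}
For $v\in V$ let $\chi(v)=\pm\min\operatorname{sp}(v^*v)$, with the plus
sign exactly when $v$ is invertible. The sign is locally constant on $L_0$,
so $\chi$ is continuous. Since $X$ is convex, a partition of unity gives a
continuous $\kappa:V\to X$ with $\kappa(v)(v^*v)<|\chi(v)|+\ep$. By
\eqref{margin}, the map
\[
\Phi(x,v)=\bigl(v-b(x,\kappa(v)),\ \chi(v),\ c(x,\kappa(v))\bigr)
\in V\oplus\R\oplus\C^k
\]
has no zeros. So it has degree zero on $\bB\times\bB'$, where $\bB'$ is a
ball about $0$ in $V$ of radius greater than $1+\sup\|b\|$.

Extend $h$ radially to $\bB$, and write $h(x)=(t(x),c_0(x))$ and
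$g(h(x))=(b_0(x),c_0(x))$. Note that $\chi(b_0(x))=t(x)|t(x)|$. Join $\Phi$
by straight line homotopies successively to
\[
(v-b_0(x),\chi(v),c_0(x)),\qquad (v-b_0(x),h(x)),\qquad (v,h(x)).
\]
There are no zeros with $v\in\partial\bB'$, because the first coordinate is
nonzero. Let $x\in\partial\bB$. Then the first homotopy is constant. In the
second, if $v=b_0(x)$ then the middle coordinate has the sign of $t(x)$,
and $(t(x),c_0(x))\ne0$. In the third, $h(x)\ne0$. Hence $\Phi$ has degree
$\pm n$, a contradiction. \QED

\medskip
To show that there are no other homotopy classes, we use the following
standard results of homotopy theory. They are needed only in the proofs of
2.5 and 2.6. A spectrum is \emph{$n$-connective} if its homotopy groups
vanish below degree $n$, and $\bS$ is the sphere spectrum.

\head{2.4 Known results.}
Let $T$ be a nonempty compact convex set of finite dimension. Sheaves of
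spaces or of spectra on $T$, and their limits and colimits, are meant in the
homotopical sense of \cite{Lu}. Write $\Gamma$ for global sections.

(1) The spaces of local sections of a space over $T$ form a sheaf. The
constant sheaf with value $Z$ has global sections $Z$ (\cite{Lu},
Section 7.1).

(2) Equivalences and connectivity of maps of sheaves can be tested on
stalks, and $\Gamma$ lowers the connectivity of a map by at most $\dim T$
(\cite{Lu}, Sections 7.2.1 and 7.2.3).

(3) $\Gamma$ preserves filtered colimits (\cite{Lu}, Sections 7.3.1 and
7.3.4). Being exact, it therefore preserves all colimits of sheaves of
spectra.

(4) There is a natural tower $Z\to\cdots\to P_2Z\to P_1Z=
\Omega^\infty\Sigma^\infty Z$ of functors of a pointed space $Z$, each
commuting with filtered colimits. If $Z$ is simply connected, then
$Z\to P_jZ$ is $(j+2)$-connected. The fiber of $P_jZ\to P_{j-1}Z$ is
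naturally
$\Omega^\infty\bigl((\partial_j\wedge Z^{\wedge j})_{h\Sigma_j}\bigr)$, where
$\partial_j$ is a spectrum with an action of the symmetric group whose
underlying spectrum is a wedge of spheres of dimension $1-j$. (This is the
Goodwillie tower of the identity; see \cite{Go} and \cite{Jo}.)

\medskip
Let $W$ be a finite dimensional real vector space. For an open set
$U\subset T\times W$, let $\cF_U$ be the sheaf of sections of $U\to T$, and
let
\[
L(U)=\{w\in W:T\times\{w\}\subset U\},
\]
an open subset of $W$. Evaluation identifies the stalk of $\cF_U$ at $q$,
up to weak equivalence, with the fiber $U_q$. Indeed, suppose we are given
sections near $q$ parametrized by the boundary of a simplex, and a filling
of their values in $U_q$. By the Tietze theorem these extend to a family of
$W$-valued functions parametrized by the simplex. Since $U$ is open, these
functions are sections of $U$ on a smaller neighborhood of $q$.

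\head{2.5 Lemma.}
Let $T$ be a nonempty compact convex set of positive semidefinite quadratic
forms on $W$, and let $U=\{(q,w):q(w)>0\}$. Then the map
\[
\Sigma^\infty_+L(U)\to\Gamma(\Sigma^\infty_+\cF_U)
\]
given by constant sections is an equivalence.

\pf
The map is defined and natural for all open $U\subset T\times W$. Call $U$
\emph{good} if it is an equivalence. A directed union of good sets is good,
by 2.4(2), 2.4(3) and compactness of $T$. If $U'$, $U''$ and $U'\cap U''$
are good and $L(U'\cup U'')=L(U')\cup L(U'')$, then $U'\cup U''$ is good.
Indeed, both sides then give pushout squares; for the sheaves one checks
this on stalks and applies 2.4(3).

We claim that every set
\[
U=\Bigl((O_0\times W)\cup\bigcup_{i=1}^n(O_i\times Z_i)\Bigr)
\cap(T\times Z_0)
\]
is good, where the $Z_i\subset W$ are open and the $O_i\subset T$ are open
with convex (possibly empty) complements. If $n=0$, put $F=T\setminus O_0$.
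Comparing stalks, we see that $\Sigma^\infty_+\cF_U$ is the smash product
of $(Z_0)_+$ with the fiber of the restriction map from the constant sheaf
$\bS$ on $T$ to the direct image of the constant sheaf $\bS$ on $F$. So
\[
\Gamma(\Sigma^\infty_+\cF_U)\simeq (Z_0)_+\wedge
\operatorname{fib}\bigl(\Gamma(T;\bS)\to\Gamma(F;\bS)\bigr).
\]
By 2.4(1), this is zero if $F\ne\emptyset$ and is $\Sigma_+^\infty Z_0$ if
$F=\emptyset$. In these two cases $L(U)$ is $\emptyset$ and $Z_0$
respectively, so $U$ is good.

If $n>0$, form $U'$ by omitting $O_n\times Z_n$. Form $U''$ from $U'$ by
replacing $O_0$ with $O_0\cup O_n$ and $Z_0$ with $Z_0\cap Z_n$. Then
$U=U'\cup U''$, and $U'\cap U''$ is obtained from $U'$ by replacing $Z_0$
with $Z_0\cap Z_n$. So $U'$, $U''$ and $U'\cap U''$ are good by induction.
The slice of $U$ over $w$ is that of $U''$ if $w\in Z_n$, and that of $U'$
otherwise. Hence $L(U)=L(U')\cup L(U'')$, and the claim follows.

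Now let $U$ be as in the statement, and let $q_0(w_0)=2\eta>0$. The set
$O=\{q:q(w_0)>\eta\}$ contains $q_0$ and has convex complement, and
$O\times Z\subset U$ for a small ball $Z$ about $w_0$. Thus $U$ is a
directed union of sets covered by the claim. \QED

\head{2.6 Proposition.}
Let $T$ be a nonempty compact convex set of positive semidefinite quadratic
forms on a finite dimensional real vector space $V$. Assume that some
$v\in V$ satisfies $q(v)>0$ for all $q\in T$. Let $m\ge2$ and
\[
U=\{(q,v,c)\in T\times V\times\R^m:q(v)+|c|^2>0\}.
\]
Then $L(U)\to\Gamma(\cF_U)$ is bijective on $\pi_d$ for $d\le2m-3$.

\pf
Write $\cF=\cF_U$, and use a constant section $(0,c)$ as base point. For
$j\ge1$ let $U_j\subset T\times(V\oplus\R^m)^j$ be defined by
$\sum_i(q(v_i)+|c_i|^2)>0$. This is the union of the open set where the
last summand is positive and the open set where the sum of the others is
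positive. By induction, $\cF_{U_j}$ is therefore the $j$-fold join of
$\cF$, which is $\Sigma^{j-1}\cF^{\wedge j}$. As in Lemma 2.2, $L(U_j)$ is
weakly equivalent to the join of a nonempty space with $S^{jm-1}$, so it is
$(jm-1)$-connected. Lemma 2.5, after the base points are split off, gives
\begin{equation}\label{smash}
\Gamma(\Sigma^\infty\cF^{\wedge j})\simeq\Sigma^{1-j}\Sigma^\infty L(U_j).
\end{equation}
This spectrum is $(jm-j+1)$-connective.

Apply the tower of 2.4(4) to $\cF$ on each open set and sheafify. The stalks
of the resulting sheaf $P_j\cF$ are the spaces $P_jU_q$. Each $U_q$ is the
complement of a linear subspace of codimension at least $m+1$, and so is
simply connected. By 2.4(2), the connectivity of
$\Gamma(\cF)\to\Gamma(P_j\cF)$ tends to infinity with $j$. By 2.4(3), the
fiber of $\Gamma(P_j\cF)\to\Gamma(P_{j-1}\cF)$ over the base point is
\[
\Omega^\infty\Bigl(\bigl(\partial_j\wedge
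\Gamma(\Sigma^\infty\cF^{\wedge j})\bigr)_{h\Sigma_j}\Bigr).
\]
Homotopy orbits preserve connectivity, so the spectrum here is
$(j(m-2)+2)$-connective. For $j\ge2$ the fiber is thus $(2m-3)$-connected.

By \eqref{smash}, $\Gamma(P_1\cF)\simeq\Omega^\infty\Sigma^\infty L(U)$,
which is connected. It follows that all the $\Gamma(P_j\cF)$ are connected,
and that the second map in
\[
L(U)\to\Gamma(\cF)\to\Omega^\infty\Sigma^\infty L(U)
\]
is bijective on $\pi_d$ for $d\le2m-3$. The composite is the stabilization
map of an $(m-1)$-connected space, so it is bijective in that range by the
Freudenthal theorem. \QED

\head{2.7 Corollary.}
The space $N_k$ is $(2k-1)$-connected for $k\ge1$, and
$\pi_{2k}(N_k)\cong\Z$ for $k\ge2$.

\pf
Let $V\subset\Ot$ be a finite dimensional subspace containing $1$. Each
$\omega\in X$ defines a form $q_\omega(v)=\omega(v^*v)$ on $V$, and these
forms make up a compact convex set $T_V$. Composition with
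$\omega\mapsto q_\omega$ gives a bounded linear map
$C(T_V,V\oplus\C^k)\to\cE_k$. The inverse image of $N_k$ is the space
$\Gamma(\cF_U)$ of Proposition 2.6, with $m=2k$, and $L(U)\subset L_k$.

As $V$ increases, the ranges of these linear maps increase, and their union
is dense by the Stone--Weierstrass theorem. Since $N_k$ is open, piecewise
linear approximation shows that every element of $\pi_d(N_k)$ comes from
one of the spaces $\Gamma(\cF_U)$. Hence $\pi_d(L_k)\to\pi_d(N_k)$ is
surjective for $d\le4k-3$. Now use Lemmas 2.2 and 2.3. \QED

\head{2.8 Proposition.}
Fix $\omega_0\in X$, and for $k\ge0$ let
$J_k=\{a\in\cK(\cE_k):a(\omega_0)=0\}$.
\begin{enumerate}
\item[(1)] $J_k$ is separable, type I, and $KK$-equivalent to zero.
\item[(2)] $M(J_k)$ contains $\Oi$ unitally, and $M(J_0)$ contains $\Ot$
unitally.
\item[(3)] $\cU(J_k)$ is $2k$-connected, and
$\pi_{2k+1}(\cU(J_k))\cong\pi_{2k+2}(N_{k+1})$. This group is $\Z$ if
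$k\ge1$, and has an element of infinite order if $k=0$.
\end{enumerate}

\pf
(1) By Kasparov's stabilization theorem, $J_\infty=\varinjlim J_k$ is
isomorphic to $C_0(X\setminus\{\omega_0\})\otimes\cK$. This algebra is
contractible because $X$ is convex, and $J_k$ is a full hereditary
subalgebra of it.

(2) The constant section $1$ is a unit vector, so $C(X)$ is a direct summand
of $\cE$. The action of $\Ot$ gives $\cE\cong\cE\oplus\cE$. So
$\cE_k\oplus\cE_k$ is isomorphic to a direct summand of $\cE$, and hence of
$\cE_k$. Thus $\cL(\cE_k)$ is properly infinite, and it maps unitally to
$M(J_k)$.

(3) Let $x,y\in\cE_k$ be unit vectors, meaning that
$\langle x,x\rangle=\langle y,y\rangle=1$, and put
$\theta_{y,x}=y\langle x,\cdot\,\rangle$. If $y$ is close to $x$, then
$\theta_{y,x}+(1-\theta_{y,y})(1-\theta_{x,x})$ is close to $1$. Its polar
part $r(y,x)\in\cU(\cK(\cE_k))$ depends continuously on $(y,x)$, takes $x$
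to $y$, and equals $1$ in every fiber in which $x$ and $y$ agree.

For $k\ge1$ let $R_k$ be the set of unit vectors $x$ with
$x(\omega_0)=e_k$. The space $N_k$ deforms onto the set of all unit vectors.
Evaluation at $\omega_0$ maps that set to the unit sphere of an infinite
dimensional Hilbert space, which is contractible. This map is locally
trivial: form $r(y,x)$ in the fiber, and lift its logarithm continuously to
$\cK(\cE_k)$ by the Bartle--Graves theorem. Hence $R_k\to N_k$ is a weak
equivalence.

The unitaries $r(y,x)$ also provide local sections of the map
$u\mapsto ue_k$ from $\cU(J_k)$ to $R_k$. It is therefore a principal bundle
over an open and closed subset of $R_k$, with group $\cU(J_{k-1})$. So for
$k\ge0$ we have exact sequences
\begin{equation}\label{les}
\pi_{d+1}(\cU(J_{k+1}))\to\pi_{d+1}(N_{k+1})\to
\pi_d(\cU(J_k))\to\pi_d(\cU(J_{k+1})).
\end{equation}
By Corollary 2.7, the last map is injective for $d\le2k$. Since
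$\varinjlim_k\pi_d(\cU(J_k))=\pi_d(\cU(J_\infty))=0$, we conclude that
$\cU(J_k)$ is $2k$-connected for every $k$. For $d=2k+1$ the outer terms of
\eqref{les} now vanish. The last sentence of (3) follows from Corollary 2.7
and Lemma 2.3. \QED

\head{2.9 Remark.}
The algebra $C^*(\Ot,C(X),\cK(\cE))$ of \cite{RRT} is an extension of
$C(X)\otimes\Ot$ by $\cK(\cE)$, and $\cK(\cE)$ is an extension of $\cK$ by
$J_0$. Since $\cU(J_0)$, $\cU(\cK)$ and $\cU(C(X)\otimes\Ot)$ are connected,
so is its unitary group. Thus that particular algebra is $K_1$-injective,
contrary to the expectation expressed in \cite{RRT}.

\section{Simple generalized direct limits}

We now replace a nonsimple properly infinite algebra $A$ by a simple one,
without changing $\cU(A)/\cU_0(A)$. The usual method of adding point
evaluations as direct summands is not available. By 1.2(2), a unitary with
trivial $K_1$-class becomes homotopic to $1$ as soon as it is a direct sum
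over two full properly infinite corners.

Instead we spread a homotopy of homomorphisms along a quasicentral
approximate identity. This device comes from Voiculescu \cite{Vo} and from
Connes and Higson \cite{CH}. It produces approximately multiplicative maps
from $A$ to $A$ which are homotopic to the identity and make nonzero
elements full. We then take a generalized direct limit in the sense of
Blackadar and Kirchberg \cite{BK}. (For another use of such limits to
produce simple algebras, see \cite{FL}.)

\head{3.1 Notation.}
Throughout this section, $J$ is a nonzero separable type I \CA, and
$B\subset M(J)$ is a Kirchberg algebra containing the identity. Regarding
elements of $B$ as constant functions, put
\[
I=C_0((0,1),J)\qquad\text{and}\qquad A=B+I\subset C([0,1],M(J)).
\]
Let $\rho:A\to B$ be evaluation at $0$. Thus $A$ is a split extension of
$B$ by $I$, and is separable, unital and nuclear.

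\head{3.2 Lemma.}
(1) Every element of $A\setminus I$ is full in $A$.

(2) There is a homotopy $(\sigma_t)_{t\in[0,1]}$ of unital homomorphisms
from $A$ to $B$ such that $\sigma_0=\rho$ and $\sigma_1$ is injective.

\pf
(1) Otherwise some maximal ideal $K$ is not contained in $I$. Since $A/I$
is simple, $K+I=A$. So $A/K$ is a simple unital quotient of the type I
algebra $I$, and hence is a matrix algebra. This is impossible, since it
contains $B$.

(2) The algebra $C=B+C([0,1],J)$ is also a split extension of $B$ by a
type I ideal. Let $\pi:C\to B$ be the quotient map. Choose a proper isometry
$w\in B$. The projection $p=1-ww^*$ has trivial $K_0$-class, so $pBp$
contains $\Ot$ unitally. By Kirchberg's embedding theorem \cite{KP}, there
is a unital embedding $\iota:C\to pBp$. Then $j(c)=w\pi(c)w^*+\iota(c)$
defines a unital embedding of $C$ in $B$, and, taking $\iota$ to factor
through $\Ot$, we have $[j|_B]=[\id_B]$ in $KK(B,B)$. By 1.2(3), after
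conjugating $j$ by a unitary we may assume that $j|_B$ is homotopic to
$\id_B$.

Define $\tau_t:A\to C$ by $\tau_t(a)(x)=a(tx)$. Then $\rho$ is homotopic to
$j\circ\rho=j\circ\tau_0$, which is homotopic to the injective map
$j\circ\tau_1$. \QED

\head{3.3 Lemma.}
Let $F\subset A$ be compact and let $\ep>0$. There is a point-norm
continuous path $(\alpha^t)_{t\in[0,1]}$ of $(F,\ep)$-multiplicative ucp
maps from $A$ to $A$, with $\alpha^0=\id_A$ and
$\rho\circ\alpha^1=\sigma_1$.

\pf
We may assume that $F$ lies in the unit ball. Choose $N$ such that
$\|\sigma_t(a)-\sigma_{t'}(a)\|\le\ep/2$ for $a\in F$ and $|t-t'|\le1/N$.
Let $g_0,\dots,g_N$ be the piecewise linear partition of unity on $[0,1]$
with $g_i(l/N)=\delta_{il}$. Let $(f_n)$ be an approximate identity of
positive contractions for $I$ which is quasicentral in $A$, and put
$h_n=1-f_n$. Define ucp maps
\[
\theta_n^t(a)=g_0(h_n)^{1/2}\,a\,g_0(h_n)^{1/2}
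+\sum_{i=1}^N g_i(h_n)^{1/2}\sigma_{ti/N}(a)g_i(h_n)^{1/2}.
\]
Since $\rho(h_n)=1$, we have $\rho\circ\theta_n^1=\sigma_1$.

Put $A'=C([0,1],A)$. The maps $\theta^t_n$ together define
$\theta:A\to\ell^\infty(A')/c_0(A')$. In this quotient the element
$h=(h_n)$ commutes with $A'$ and annihilates $I$. For $a\in A$ define
$a_i\in A'$ by $a_i(t)=\sigma_{ti/N}(a)$, so that $a_0=\rho(a)$. Then
\[
\theta(a)=(a-\rho(a))+\sum_{i=0}^Ng_i(h)a_i.
\]
Using $g_i(h)x=\delta_{i0}x$ for $x\in I$, we obtain
\[
\theta(a)\theta(b)-\theta(ab)=\sum_{i,l=0}^Ng_i(h)g_l(h)\,a_i(b_l-b_i).
\]
The right side is a homomorphic image of the function
$\sum g_ig_l\,a_i(b_l-b_i)$ in $C([0,1],A')$. Its values are convex
combinations of elements $a_i(b_l-b_i)$ with $|i-l|\le1$, so its norm is at
most $\ep/2$ for $a,b\in F$. Since $F$ is compact, for large $n$ all the
maps $\theta_n^t$ are $(F,\ep)$-multiplicative.

At $t=0$ the formula for $\theta$ shows that $\theta_n^0\to\id_A$ pointwise.
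So for large $n$ the straight line from $\id_A$ to $\theta_n^0$ also
consists of $(F,\ep)$-multiplicative ucp maps. Follow it by
$(\theta_n^t)_{t\in[0,1]}$. \QED

\medskip
Recall from \cite{CH} that an asymptotic morphism from $A$ to $D$ is given
by a homomorphism from $A$ to $C_b([1,\infty),D)/C_0([1,\infty),D)$, and that
a homotopy is an asymptotic morphism to $C([0,1],D)$. For separable algebras,
homotopy classes can be composed: $(\varphi_s)$ followed by $(\psi_r)$ is
represented by $\psi_{r(s)}\circ\varphi_s$ for any continuous $r(s)$ which
grows fast enough. We do not suspend or stabilize.

\head{3.4 Theorem.}
There are a simple separable nuclear unital \CA\ $D$, and unital asymptotic
morphisms $\beta$ from $A$ to $D$ and $\gamma$ from $D$ to $A$, such that
both composites are unitally homotopic to the identity.

\pf
Choose a dense sequence $(a_i)$ in $A$ which has a subsequence dense in the
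set of positive elements of norm one. We choose inductively compact sets
$F_n\subset A$, numbers $\ep_n>0$, and paths $(\alpha_n^t)$ given by
Lemma 3.3 for $(F_n,\ep_n)$. Write $\alpha_n=\alpha_n^1$,
$\alpha_{n,n}=\id_A$, and
$\alpha_{m,n}=\alpha_{m-1}\circ\cdots\circ\alpha_n$ for $m>n$. These maps
are completely isometric, since $\rho\circ\alpha_n=\sigma_1$ is. We require:
\begin{enumerate}
\item[(a)] $\ep_{n+1}\le\ep_n/2$, and $\alpha_n^t(F_n)\subset F_{n+1}$ for
all $t$. In particular, $F_n\subset F_{n+1}$.
\item[(b)] $\alpha_{n,l}(a_i)\in F_n$ for $i,l\le n$.
\item[(c)] Let $i,l\le n$, let $a_i$ be positive of norm one, and put
$b=\alpha_{n+1,l}(a_i)$. Then $(\lambda(b)-\frac12)_+$ is full for every
$(F_{n+1},2\ep_{n+1})$-multiplicative ucp map $\lambda$ from $A$ to a unital
\CA.
\end{enumerate}
To arrange (c), note that $\|\rho(b)\|=1$. By Lemma 3.2(1), there are
finitely many $x_j\in A$ with $\sum x_j^*(b-\frac12)_+x_j=1$. Polynomial
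approximation shows that
$\sum\lambda(x_j)^*(\lambda(b)-\frac12)_+\lambda(x_j)$ is invertible
provided $F_{n+1}$ is large enough and $\ep_{n+1}$ is small enough.

Define completely isometric ucp maps $\beta_n:A\to\ell^\infty(A)/c_0(A)$ by
$\beta_n(a)=(\alpha_{m,n}(a))_{m\ge n}$. Then
$\beta_n=\beta_{n+1}\circ\alpha_n$. Errors in multiplicativity add under
composition, so (a) gives the following.
\begin{enumerate}
\item[($*$)] If $n\le n_1<\cdots<n_p<l$, then
$\alpha_{n_p}^{t_p}\circ\cdots\circ\alpha_{n_1}^{t_1}$ and its composite with
$\beta_l$ are $(F_n,2\ep_n)$-multiplicative. So is $\beta_n$.
\end{enumerate}
The operator systems $D_n=\beta_n(A)$ increase. Let $D$ be the closure of
their union. The sets $\beta_n(F_n)$ increase, and by (b) their union is
dense in $D$. So $D$ is a separable unital \CA\ by ($*$).

\emph{Nuclearity.} Given a finite subset of $D_n$, choose ucp maps
$\mu:A\to M_k$ and $\nu:M_k\to A$ whose composite is close to the identity
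on the inverse image of that set under $\beta_n$. Extend
$\mu\circ\beta_n^{-1}$ from $D_n$ to $D$ by Arveson's theorem, and follow
it by $\beta_n\circ\nu$. This approximates $\id_D$ on the given set.

\emph{Simplicity.} Let $K$ be an ideal of $D$ containing a positive element
$d$ of norm one. Each $\beta_l$ is a unital order isomorphism onto $D_l$, so
there are $l$ and a positive $a_i$ of norm one with
$\|\beta_l(a_i)-d\|<\frac12$. Then $(\beta_l(a_i)-\frac12)_+\in K$. This
element is full by (c), applied with $n\ge i,l$ and $\lambda=\beta_{n+1}$.
So $K=D$.

\emph{The asymptotic morphisms.} For integers $m\ge1$ and $t\in[0,1]$, put
\[
\beta_{m+t}=\beta_{m+1}\circ\alpha_m^{1-t}:A\to D
\qquad\text{and}\qquad
\gamma_{m+t}=\alpha_m^t\circ\beta_m^{-1}:D_m\to A.
\]
These definitions are consistent at the integers. By ($*$),
$\beta=(\beta_s)$ is a unital asymptotic morphism. For $x\in D_n$, the
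function $s\mapsto\gamma_s(x)$ is defined and continuous on $[n,\infty)$.
We thus get a ucp map $\gamma$ from $\bigcup D_n$, and hence from $D$, to
$C_b([1,\infty),A)/C_0([1,\infty),A)$. Let $x=\beta_n(a)$ and
$y=\beta_n(b)$ with $a,b\in F_n$, and put $z=\beta_n(ab)$. By ($*$),
\[
\|xy-z\|\le2\ep_n\qquad\text{and}\qquad
\|\gamma_s(z)-\gamma_s(x)\gamma_s(y)\|\le2\ep_n\quad(s\ge n).
\]
So $\|\gamma(xy)-\gamma(x)\gamma(y)\|\le4\ep_n$. For fixed $x$ and $y$ we
may take $n$ arbitrarily large. Hence $\gamma$ is a homomorphism.

\emph{The composites.} Let
$\Delta=\{(r,s):s\ge1,\ r\ge\lceil s\rceil\}$. For $(r,s)\in\Delta$ the map
$\gamma_r\circ\beta_s$ is defined on $A$, and $\beta_r\circ\gamma_s$ is
defined on $D_n$ once $s\ge n$. Both are pointwise continuous in $(r,s)$.
For $s\ge n$, the maps $\gamma_r\circ\beta_s$ and
$\beta_r\circ\gamma_s\circ\beta_n$ have the form in ($*$). As in the
previous paragraph, both families are therefore asymptotically
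multiplicative as $s\to\infty$, uniformly in $r$.

The two composites are represented by restricting these families to a curve
$(r(s),s)$ in $\Delta$ with $r$ growing fast enough. Reparametrize this
curve and slide it in the $r$ direction, within $\Delta$, to the staircase
which runs from $(m,m)$ through $(m+1,m)$ to $(m+1,m+1)$ for each $m$. This
is a homotopy of unital asymptotic morphisms. On the two halves of the $m$th
step we have
\begin{align*}
\gamma_{m+t}\circ\beta_m&=\alpha_m^t,&
\gamma_{m+1}\circ\beta_{m+t}&=\alpha_m^{1-t},\\
\beta_{m+t}\circ\gamma_m&=\beta_{m+1}\circ\alpha_m^{1-t}\circ\beta_m^{-1},&
\beta_{m+1}\circ\gamma_{m+t}&=\beta_{m+1}\circ\alpha_m^{t}\circ\beta_m^{-1}.
\end{align*}
In each row we start at the identity, follow a path, and return along the
same path. Shortening all these excursions simultaneously gives a homotopy
to the identity. \QED

\head{3.5 Corollary.}
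Suppose that $J$ is $KK$-equivalent to zero. Then there is a simple
separable nuclear properly infinite unital \CA\ $D$ with
$G(D)\cong\pi_1(\cU(J))$, and a $KK$-equivalence from $B$ to $D$ taking
$[1_B]$ to $[1_D]$.

\pf
The inclusion $B\to A$ is a $KK$-equivalence. We have
$\cU(A)=\cU(I)\rtimes\cU(B)$, and $B$ is $K_1$-injective by \cite{Cu}. So
$G(A)\cong\pi_0(\cU(I))=\pi_1(\cU(J))$.

Let $D$ be as in Theorem 3.4. A unital asymptotic morphism $(\varphi_s)$
induces a homomorphism on $\cU/\cU_0$, by sending $u$ to the polar part of
$\varphi_s(u)$ for large $s$. This construction respects homotopy,
composition, and the map to $K_1$. Hence $G(D)\cong G(A)$. The class of
$\beta$ is invertible in $E$-theory, which agrees with $KK$-theory for
separable nuclear algebras \cite{CH}. Finally, $A$ contains two isometries
with orthogonal ranges. These relations are stable (\cite{LP}, Lemma 1.3),
so applying $\beta_s$ for large $s$ shows that $D$ is properly infinite.
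\QED

\section{The range of the invariant}

We now combine the two preceding sections. Tensoring $J_2$ with a
commutative algebra turns the group $\Z$ of Proposition 2.8 into any
prescribed countable abelian group. The main theorem follows, and we end
with its consequences for homomorphisms from Cuntz algebras.

\head{4.1 Lemma.}
For every countable abelian group $\Lambda$ there is a compact metrizable
pointed space $(Y,y_0)$ such that
$J=C_0(Y\setminus\{y_0\})\otimes J_2$ satisfies $\pi_1(\cU(J))\cong\Lambda$.

\pf
Write $\Lambda$ as an increasing union of finitely generated subgroups
$\Lambda_n$. Choose resolutions
$0\to\Z^{p_n}\to\Z^{q_n}\to\Lambda_n\to0$, and lift the inclusions to maps
of resolutions. Based homotopy classes of maps between finite wedges of
$3$-spheres correspond bijectively to integer matrices. Let $Y_n$ be the
mapping cone of the map $\bigvee_{q_n}S^3\to\bigvee_{p_n}S^3$ which induces
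$\Z^{p_n}\to\Z^{q_n}$ on $H^3$. Then $H^4(Y_n;\Z)=\Lambda_n$, and the maps
of resolutions give based maps $Y_{n+1}\to Y_n$ inducing the inclusions. Put
$Y=\varprojlim Y_n$.

By Proposition 2.8, $\cU(J_2)$ is $4$-connected with $\pi_5\cong\Z$. The
suspension $\Sigma Y_n$ has dimension at most $5$. So the Hopf--Whitney
theorem gives natural group isomorphisms
$[\Sigma Y_n,\cU(J_2)]\cong H^5(\Sigma Y_n;\Z)=\Lambda_n$. Homotopy groups
of unitary groups commute with direct limits of \CA s, whence
\[
\pi_1(\cU(J))\cong\varinjlim\,[\Sigma Y_n,\cU(J_2)]\cong\Lambda.
\]
\QED

\head{4.2 Theorem.}
Let $B$ be a unital Kirchberg algebra.

(1) There are a simple separable nuclear properly infinite unital \CA\ $D$
and a $KK$-equivalence from $B$ to $D$ taking $[1_B]$ to $[1_D]$, such that
$G(D)$ has an element of infinite order. In particular, $D$ is not
$K_1$-injective.

(2) Suppose that $B$ embeds unitally in $\Oi$, for example that $B=\Oi$.
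Then for every countable abelian group $\Lambda$ there are a simple
separable nuclear properly infinite unital \CA\ $D$ with
$G(D)\cong\Lambda$, and a $KK$-equivalence from $B$ to $D$ taking $[1_B]$ to
$[1_D]$.

\pf
(1) By \cite{KP}, $B$ embeds unitally in $\Ot$, and hence in $M(J_0)$. Apply
Corollary 3.5 and Proposition 2.8 with $J=J_0$.

(2) If $\Lambda=0$, take $D=B$. Otherwise let $J$ be as in Lemma 4.1. By
Proposition 2.8 it is separable, type I and $KK$-equivalent to zero, and
there are unital embeddings $B\to\Oi\to M(J)$. Apply Corollary 3.5. \QED

\head{4.3 Corollary.}
Let $\Lambda$ be a countable abelian group. There is a simple separable
nuclear unital \CA\ $D$ satisfying the Universal Coefficient Theorem, with
\[
(K_0(D),[1_D],K_1(D))\cong(\Z,1,0)\qquad\text{and}\qquad
\cU(D)/\cU_0(D)\cong\Lambda,
\]
such that the homotopy classes of unital homomorphisms $\Oi\to D$ are in
bijection with $\Lambda$. The same is true of the classes for the relations
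(3) and (4) of Proposition 1.4. In particular, the number of classes can be
any of $1,2,\dots,\aleph_0$, and no other nonzero number is possible for a
separable target.

\pf
Combine Theorem 4.2(2), for $B=\Oi$, with Proposition 1.4. For the last
statement, note that $\cU(D)/\cU_0(D)$ is countable when $D$ is separable.
\QED

\head{4.4 Corollary.}
There is a simple separable nuclear unital \CA\ $D$, $KK$-equivalent to
zero, which admits infinitely many pairwise nonhomotopic unital embeddings
of $\Ot$.

\pf
Take $B=\Ot$ in Theorem 4.2(1). Then $1_D$ is properly infinite and has
trivial $K_0$-class, so by \cite{Cu} there is a unital homomorphism
$\varphi:\Ot\to D$. The formula $\psi(s_j)=u\varphi(s_j)$ gives a
homeomorphism from $\cU(D)$ onto the space of unital homomorphisms
$\psi:\Ot\to D$, and $\cU(D)$ has infinitely many components. \QED

\head{4.5 Remark.}
The existence of a simple nuclear properly infinite algebra which is not
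$K_1$-injective does not depend on 2.4--2.7. Lemma 2.3 and the exact
sequence \eqref{les} already show that one of $\pi_1(\cU(J_0))$ and
$\pi_2(\cU(J_1))$ is nonzero. One can then apply Corollary 3.5, with
$B=\Oi$, to $J_0$ or to $C_0((0,1),J_1)$.

\begin{thebibliography}{STW}

\bibitem[BK]{BK} B. Blackadar and E. Kirchberg, \emph{Generalized inductive
limits of finite-dimensional $C^*$-algebras}, Math. Ann. {\bf 307} (1997),
343--380.

\bibitem[BRR]{BRR} E. Blanchard, R. Rohde and M. R\o rdam, \emph{Properly
infinite $C(X)$-algebras and $K_1$-injectivity}, J. Noncommut. Geom.
{\bf 2} (2008), 263--282.

\bibitem[CH]{CH} A. Connes and N. Higson, \emph{D\'eformations, morphismes
asymptotiques et $K$-th\'eorie bivariante}, C. R. Acad. Sci. Paris S\'er. I
{\bf 311} (1990), 101--106.

\bibitem[Cu]{Cu} J. Cuntz, \emph{$K$-theory for certain $C^*$-algebras},
Ann. of Math. {\bf 113} (1981), 181--197.

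\bibitem[FL]{FL} X. Fu and H. Lin, \emph{Tracial approximation in simple
$C^*$-algebras}, arXiv:2004.10901.

\bibitem[Ga]{Ga} J. Gabe, \emph{Classification of $\Oi$-stable
$C^*$-algebras}, Mem. Amer. Math. Soc. {\bf 293} (2024); arXiv:1910.06504.

\bibitem[Ge]{Ge} E. Germain, \emph{$KK$-theory of the full free product of
unital $C^*$-algebras}, J. Reine Angew. Math. {\bf 485} (1997), 1--10.

\bibitem[Go]{Go} T. G. Goodwillie, \emph{Calculus II: Analytic functors},
$K$-Theory {\bf 5} (1992), 295--332; \emph{Calculus III: Taylor series},
Geom. Topol. {\bf 7} (2003), 645--711.

\bibitem[Jo]{Jo} B. Johnson, \emph{The derivatives of homotopy theory},
Trans. Amer. Math. Soc. {\bf 347} (1995), 1295--1321.

\bibitem[KP]{KP} E. Kirchberg and N. C. Phillips, \emph{Embedding of exact
$C^*$-algebras in the Cuntz algebra $\Ot$}, J. Reine Angew. Math. {\bf 525}
(2000), 17--53.

\bibitem[LP]{LP} H. Lin and N. C. Phillips, \emph{Approximate unitary
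equivalence of homomorphisms from $\Oi$}, J. Reine Angew. Math. {\bf 464}
(1995), 173--186.

\bibitem[Lu]{Lu} J. Lurie, \emph{Higher Topos Theory}, Ann. of Math. Studies
{\bf 170}, Princeton University Press, 2009.

\bibitem[Ph]{Ph} N. C. Phillips, \emph{A classification theorem for nuclear
purely infinite simple $C^*$-algebras}, Doc. Math. {\bf 5} (2000), 49--114.

\bibitem[RRT]{RRT} A. G. Ravnanger, M. R\o rdam and R. Toyota, \emph{Proper
infiniteness does not imply $K_1$-injectivity}, arXiv:2612.11305.

\bibitem[Rr]{Rr} M. R\o rdam, \emph{A simple $C^*$-algebra with a finite and
an infinite projection}, Acta Math. {\bf 191} (2003), 109--142.

\bibitem[STW]{STW} C. Schafhauser, A. Tikuisis and S. White, \emph{Nuclear
$C^*$-algebras: 99 problems}, arXiv:2506.10902.

\bibitem[To]{To} A. S. Toms, \emph{A simple $C^*$-algebra which is not
$K_1$-injective}, arXiv:2609.09535.

\bibitem[Vo]{Vo} D. Voiculescu, \emph{A note on quasi-diagonal
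$C^*$-algebras and homotopy}, Duke Math. J. {\bf 62} (1991), 267--271.

\end{thebibliography}

\end{document}
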